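\documentclass[a4paper,leqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remarks}[equation]{Remarks}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\fp}{\mathfrak p}
\newcommand{\oE}{\overline E}
\newcommand{\adeg}{\widehat{\deg}\,}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\gr}{\operatorname{gr}}

\title{Moment maps, heights, and the arithmetic B\'ezout theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The height of a projective cycle over a number field is a sum of local
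terms. At a complex place, the derivative of the local term with respect
to the metric is an average of moment maps of tangent spaces. We apply
this to the family of quiver modules formed by the tangent spaces of two
cycles, and prove the arithmetic B\'ezout inequality with no error term,
as conjectured by Bost, Gillet and Soul\'e. We also prove Zhang's
conjecture that the GIT height of a semistable cycle is non-negative,
with a positive lower bound in positive dimension.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\oE$ be a hermitian vector bundle over the ring of integers of a
number field. An effective cycle $Y$ on the associated projective space
has a degree and a \emph{height} $h(Y)$, which measures the size of its
equations. When two cycles $Y$ and $Z$ meet properly, B\'ezout's theorem
gives the degree of $Y\cdot Z$. An \emph{arithmetic B\'ezout theorem} is a
bound for its height, of the form
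\begin{equation}\label{eq:intro}
h(Y\cdot Z)\le \deg Z\;h(Y)+\deg Y\;h(Z)+\deg Y\deg Z\,(\adeg\oE+C),
\end{equation}
where $C$ depends only on the dimensions. In this paper we prove
\eqref{eq:intro} with $C=0$, which is the best possible value (Theorem
\ref{thm:bezout}). We write the difference of the two sides as a sum of
non-negative local terms, and compute the archimedean ones as explicit
integrals.

The simplest case is that of two linear subspaces. Here \eqref{eq:intro}
with $C=0$ is the inequality of Schmidt \cite{Sc} and Struppeck--Vaaler
\cite{SV}, which also underlies the Harder--Narasimhan theory of lattices
of Stuhler and Grayson \cite{St,Gr}. For general cycles, following work of
Nesterenko, Philippon and Faltings on heights of varieties,
\eqref{eq:intro} was proved by Bost, Gillet and Soul\'e \cite{BGS}, and in
a similar form by Philippon \cite{P}. The best constant obtained in
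\cite[Theorem 5.4.4]{BGS} is
\[
C=\tfrac12(\operatorname{codim}Y+\operatorname{codim}Z)\log 2 .
\]
Bost, Gillet and Soul\'e expected that one can take $C=0$, and proved this
when one of the two cycles is linear (see the introduction and \S5.5 of
\cite{BGS}). As far as we know, the general case has remained open.

Our method has a parallel in the Hitchin--Kobayashi correspondence for quiver
bundles of \'Alvarez-C\'onsul and Garc\'{\i}a-Prada \cite{AG}. They treat a
quiver bundle as a family of quiver modules, and study a lagrangian on the
space of metrics whose derivative contains the fibrewise moment map of
King \cite{K}, shifted by stability parameters. Our setting is similar. The
tangent spaces to the cones over $Y$ and $Z$, included in the ambient
vector space, form a family of modules over the quiver
$\bullet\to\bullet\leftarrow\bullet$. The local height is the lagrangian,
and its derivative is the integral of the moment maps of these tangent
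spaces. We shift it by the expected dimension of their intersection. The
resulting function is monotone along a suitable path of metrics, because
this is so for each member of the family, and its values at the two ends
of the path are the two sides of \eqref{eq:intro}. The path is the usual
Gaussian interpolation between independent and equal vectors. Barthe and
Cordero-Erausquin \cite{BaC} used this interpolation to prove a correlation
inequality for plurisubharmonic functions, which is closely related to the
case of two hypersurfaces.

A second feature of \cite{AG} is that it plays the stability of bundles
against the stability of points in the sense of geometric invariant
theory. For heights, a similar interplay leads to a lower bound. Cornalba and Harris
\cite{CH} proved that a family of semistable cycles over a curve has
non-negative normalised degree. Bost \cite{Bo} and Zhang \cite{Z2} proved
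the arithmetic analogue up to a negative constant, depending on the
dimension of the ambient space. Zhang conjectured that his \emph{GIT height}
is in fact non-negative, and Rabindranath and Sawin \cite{RS} verified
this for zero-cycles and hyperplane arrangements. We prove it for all
semistable cycles in Theorem \ref{thm:zhang}. For the neighbouring problem
of tensor products of semistable hermitian bundles, see \cite{BC,CY}; no
tensor product theorem is used here.

\section{Cycles and heights}

This section fixes notation and lists the standard facts that we need.
References are \cite[Chapters 3 and 4]{GKZ} for Chow forms and
\cite[\S4]{BGS} for heights.

\subsection{Chow forms}\label{sub:chow}

Let $V$ be a vector space of dimension $n$ over a field $k$ of
characteristic zero, and $\PP(V)$ its space of lines. A \emph{cycle of rank
$a$} is a non-zero effective cycle $Y$ on $\PP(V)$ of pure dimension $a-1$.
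Its affine cone $\widehat Y\subset V$ has dimension $a$. If $Y$ is a
variety, the linear maps $u=(u_1,\dots,u_a):V\to k^a$ whose kernel meets
$\widehat Y\setminus 0$ over $\bar k$ form a hypersurface in $(V^*)^a$. An
equation $\Phi$ of this hypersurface is a \emph{Chow form} of $Y$. The
definition extends multiplicatively to cycles, and $\Phi$ is unique up to
a scalar. We regard the non-zero constants as the Chow forms of the empty
cycle, of rank zero. Chow forms have the following properties.
\begin{enumerate}
\item[(C1)] $\Phi(gu)=(\det g)^{\deg Y}\Phi(u)$ for $g\in GL_a$.
\item[(C2)] If $\ell\in V^*$ vanishes on no component of $Y$, then
$\Phi(\ell,u_2,\dots,u_a)$ is a Chow form of $Y\cdot\{\ell=0\}$. A Chow form
of $[y_1]+\dots+[y_\delta]$ is $\prod_i u_1(y_i)$.
\item[(C3)] The Chow forms of cycles of given rank and degree, together
with $0$, form a Zariski closed set.
\end{enumerate}

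The \emph{join} $Y\#Z$ of cycles on $\PP(V)$ and $\PP(V')$ is the cycle on
$\PP(V\oplus V')$ with cone $\widehat Y\times\widehat Z$. Its degree is
$\deg Y\deg Z$. Suppose that $V'=V$, that $Y$ and $Z$ have ranks $a$ and $b$,
and that $c=a+b-n\ge0$. The cycles \emph{meet properly} if $\widehat
Y\cap\widehat Z$ has dimension $c$. Let $\Phi$ be a Chow form of $Y\#Z$, and
let $e=(e_1,\dots,e_n)$ be a basis of $V$. Writing $(y,z)$ for a point of
$V\oplus V$, and $y_i,z_i$ for its coordinates, we put
\begin{equation}\label{eq:Psi}
\Psi_e(u_1,\dots,u_c)=\Phi\bigl(y_1-z_1,\dots,y_n-z_n,\,
u_1(z),\dots,u_c(z)\bigr).
\end{equation}

\begin{lemma}\label{lem:diagonal}
If $Y$ and $Z$ meet properly, then $\Psi_e$ is a Chow form of $Y\cdot Z$.
\end{lemma}

\begin{proof}
Cut $\widehat Y\times\widehat Z$ successively by the $n$ hyperplanes
$y_i=z_i$. Every component of every section contains the origin, and the
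last section has dimension $a+b-n$. Hence no hyperplane contains a
component of the preceding section. Applying (C2) $n$ times gives a Chow
form of the intersection of $Y\#Z$ with the diagonal. Under $(z,z)\mapsto z$
this cycle is $Y\cdot Z$ \cite[Example 8.4.5]{Fu}.
\end{proof}

\subsection{Heights}\label{sub:heights}

Let $H$ be a hermitian metric on a complex vector space $V$. A random
linear map $u:V\to\CC^a$ is \emph{$H$-Gaussian} if its entries in an
orthonormal basis are independent standard complex Gaussians. Let $m_a$ be
the expectation of $\log|\det G|$ for a Gaussian $a\times a$ matrix $G$,
with $m_0=0$. The norm of a Chow form $\Phi$ of a cycle $Y$ of rank $a$ is
defined by
\begin{equation}\label{eq:norm}
\log\|\Phi\|_H=\EE\log|\Phi(u)|-m_a\deg Y,\qquad u\ \ H\text{-Gaussian}.
\end{equation}
For the linear subspace with basis $f_1,\dots,f_a$ and Chow form
$\det(u_i(f_j))$, this norm is $|f_1\wedge\dots\wedge f_a|_H$.

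Let $K$ be a number field. A \emph{place} $v$ will mean either a prime $\fp$,
with $|x|_\fp=(N\fp)^{-\operatorname{ord}_\fp x}$, or an embedding
$\sigma:K\to\CC$, with $|x|_\sigma=|\sigma x|$. Conjugate embeddings are
counted separately, so that $\prod_v|x|_v=1$ for $x\in K^*$. A
\emph{hermitian vector bundle} $\oE$ is a projective $\cO_K$-module $E$ of
finite rank $n$, with a conjugation invariant family of hermitian metrics
on the spaces $E\otimes_\sigma\CC$. Put $V=E\otimes K$. If $\Phi$ is a Chow form
of a cycle $Y$ on $\PP(V)$, then $\|\Phi\|_\sigma$ is given by
\eqref{eq:norm}, and $\|\Phi\|_\fp$ is the largest absolute value of a
coefficient of $\Phi$ with respect to a basis of $E_\fp$.

\begin{definition}
The \emph{height} of $Y$, and the \emph{degree} and \emph{slope} of $\oE$, are
\[
h(Y)=\frac1{[K:\QQ]}\sum_v\log\|\Phi\|_v,\qquad
\adeg\oE=\frac{-1}{[K:\QQ]}\sum_v\log|e_1\wedge\dots\wedge e_n|_v,
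\]
and $\mu(\oE)=\adeg\oE/n$, where $e$ is any basis of $V$.
\end{definition}

These numbers do not change under finite extensions of $K$, and the empty
cycle has height zero. By \cite[\S\S4.1--4.3]{BGS}, $h$ is the projective
height of Bost, Gillet and Soul\'e, divided by $[K:\QQ]$. We use two formulas
from those sections. First, the Faltings height $h_F(Y)$, which is the
normalised arithmetic intersection number of $\widehat c_1(\overline{\cO(1)})^a$
with the Zariski closure of $Y$, satisfies
\begin{equation}\label{eq:faltings}
h_F(Y)=h(Y)+s_a\deg Y,\qquad s_a=\frac12\sum_{i=1}^{a-1}\sum_{j=1}^i\frac1j .
\end{equation}
Second, with respect to the orthogonal sum of the two bundles,
\begin{equation}\label{eq:join}
h(Y\#Z)=\deg Z\;h(Y)+\deg Y\;h(Z).
\end{equation}

\section{Moment map and stability}

\subsection{Change of metric}

In \S\S2.1 and 2.2, $V$ is a complex vector space and $\Phi$ is a Chow form of
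a cycle $Y$ of rank $a$ on $\PP(V)$. Given a metric $H$, let
$\omega_H=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial\log H(x,x)$ be the
Fubini--Study form. Integrals over $Y$ are taken over the smooth part of
its support, with multiplicities, so $\int_Y\omega_H^{a-1}=\deg Y$. The next
formula is known \cite{Z2,PS}; we include its short proof.

\begin{lemma}\label{lem:energy}
For any two metrics $H$ and $H'$,
\[
\log\|\Phi\|_{H'}-\log\|\Phi\|_H=\frac12\sum_{j=0}^{a-1}\int_Y
\log\frac{H'(x,x)}{H(x,x)}\;\omega_{H'}^j\wedge\omega_H^{a-1-j}.
\]
\end{lemma}

\begin{proof}
Let $m(H_1,\dots,H_a)=\EE\log|\Phi(u)|$, where the rows $u_i$ are independent
and $u_i$ is $H_i$-Gaussian. This is symmetric in the $H_i$ by (C1). For
general $u_1,\dots,u_{a-1}$, (C2) shows that $\Phi(u)$ is a constant multiple
of $\prod_iu_a(x_i)$, where $\sum_i[x_i]$ is the section of $Y$ by these
$a-1$ forms. Also, $\EE\log|u_a(x)|$ equals $\frac12\log H_a(x,x)$ plus a
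universal constant. Hence changing $H_a$ from $H$ to $H'$ adds to $m$ the
expectation of $\frac12\sum_i\log(H'/H)(x_i)$. By Crofton's formula, this is
\[
\frac12\int_Y\log(H'/H)\,\omega_{H_1}\wedge\dots\wedge\omega_{H_{a-1}} .
\]
Now change the $a$ metrics one at a time.
\end{proof}

\subsection{Moment map interpretation}

For a smooth point $[y]$ of the support of $Y$, let $T_y\subset V$ be the
tangent space to the cone at $y$. It has dimension $a$ and contains $y$. For
a subspace $T\subset V$, let $\vol_H(T)$ be the norm of a fixed generator of
its top exterior power. The logarithmic derivative of $\vol_H(T)$ along a
path of metrics does not depend on the generator.

\begin{proposition}\label{prop:moment}
For every smooth path of metrics $H_t$,
\[
\frac{d}{dt}\log\|\Phi\|_{H_t}=\int_Y\Bigl(\frac{d}{dt}\log\vol_{H_t}(T_y)\Bigr)
\,\omega_{H_t}^{a-1}.
\]
\end{proposition}

\begin{proof}
Fix $t$, and write $H=H_t$, $\omega=\omega_H$, $\xi=dH_t/dt$ and
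$f(x)=\xi(x,x)/H(x,x)$. By Lemma \ref{lem:energy}, the left hand side is
$\frac a2\int_Yf\,\omega^{a-1}$. The integrand on the right is
$\frac12\tr_H(\xi|_{T_y})$. The two agree if $a=1$, so let $a\ge2$.

Choose an orthonormal basis $f_0,\dots,f_{a-1}$ of $T_y$ with $f_0\in\CC y$.
Near $[y]$, the variety has a holomorphic parametrisation
$x(\zeta)=f_0+\sum_{j\ge1}\zeta_jf_j+O(|\zeta|^2)$. In the second order Taylor
expansions of $\log H(x,x)$ and $f(x)$, the terms of type $(1,1)$ are
$|\zeta|^2$ and $\sum_{j,l\ge1}\xi(f_j,f_l)\zeta_j\bar\zeta_l-\xi(f_0,f_0)|\zeta|^2$,
respectively. Therefore, on the smooth part of $Y$,
\[
(a-1)\,\frac{\sqrt{-1}}{2\pi}\partial\bar\partial f\wedge\omega^{a-2}
=\bigl(\tr_H(\xi|_{T_y})-af\bigr)\,\omega^{a-1}.
\]
The function $f$ is smooth on $\PP(V)$, and integration over $Y$ is a closed
current. Thus the left hand side integrates to zero, and the result
follows.
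\end{proof}

Let $\phi_y:T_y\to V$ be the inclusion, with the induced metric on $T_y$.
Then $\phi_y\phi_y^*$ is the orthogonal projection onto $T_y$. It is also the
contribution of the arrow $\phi_y$ to King's moment map at the vertex $V$
(cf.\ \cite[\S6]{K}, \cite[\S2.2]{AG}). Proposition \ref{prop:moment} says that
$\log\|\Phi\|^2$ is a Kempf--Ness functional \cite{KN}, with moment map
$\int_Y\phi_y\phi_y^*\,\omega^{a-1}$.

\subsection{Stability}\label{sub:stability}

The following notions are needed only in Section \ref{sec:zhang}. Let
$\mu_{\max}(\oE)$ be the largest slope of a non-zero subbundle of $\oE$, with
the induced metrics. The bundle is \emph{semistable} if
$\mu_{\max}(\oE)=\mu(\oE)$. Every $\oE$ has a Harder--Narasimhan filtration by
saturated subbundles, whose successive quotients are semistable with
strictly decreasing slopes \cite{St,Gr}. The number $\mu_{\max}$ is invariant
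under finite extensions of $K$ (see \cite[\S1]{BC}), and its value on an
orthogonal sum is the maximum of its values on the summands.

A cycle $Y$ of rank $a$ is \emph{semistable} if the closure of the
$SL(V)$-orbit of its Chow form $\Phi$ does not contain $0$. Given a
decomposition $V=V_1\oplus\dots\oplus V_r$, write $\Phi=\sum_p\Phi_p$, where
$p=(p_1,\dots,p_r)$ and $\Phi_p$ has degree $p_i$ in $u|_{V_i}$. Here
$\sum_ip_i=a\deg Y$. If $Y$ is semistable, then for all real numbers
$\mu_1,\dots,\mu_r$,
\begin{equation}\label{eq:HM}
\min_{\Phi_p\ne0}\ \sum_ip_i\mu_i\ \le\ \frac{a\deg Y}{n}\sum_i\mu_i\dim V_i .
\end{equation}
Indeed, a failure of \eqref{eq:HM} persists for nearby rational weights.
After subtracting their mean and clearing denominators, these define a
one-parameter subgroup of $SL(V)$ which sends $\Phi$ to $0$.

\section{The arithmetic B\'ezout theorem}\label{sec:bezout}

Our main result is the following.

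\begin{theorem}\label{thm:bezout}
Let $\oE$ be a hermitian vector bundle of rank $n$ over $\cO_K$. Let $Y$ and
$Z$ be cycles on $\PP(V)$, of ranks $a$ and $b$ with $a+b\ge n$, which meet
properly. Then
\[
h(Y\cdot Z)\le\deg Z\;h(Y)+\deg Y\;h(Z)+\deg Y\deg Z\;\adeg\oE .
\]
More precisely, the right hand side minus the left hand side equals
$[K:\QQ]^{-1}\sum_v\varepsilon_v$, where the local terms $\varepsilon_v$, defined in
\eqref{eq:eps}, are all non-negative. At an embedding $\sigma$, the term
$\varepsilon_\sigma$ is given by \eqref{eq:defect}. It vanishes if and only if
the normal spaces $T_y^\perp$ and $T_z^\perp$ are orthogonal for all smooth
points $[y]$ of $Y_\sigma$ and $[z]$ of $Z_\sigma$.
\end{theorem}

\begin{remarks}\label{rem:bezout}
(i) The reduction to the join and the diagonal is taken from \cite{BGS,P}.
There the constant $\log2$ arises because the equations $y_i-z_i$ of the
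diagonal have norm $\sqrt2$. The new step is to move the metric on $V\oplus V$
and to use the fact that the tangent spaces of a join are products.

(ii) In \cite{BGS} the intersection is formed on the scheme $\PP(E)$, and may
have components in closed fibres. Their contribution to the height is
measured by the content of the specialised Chow form \eqref{eq:Psi}, that is,
by the terms $\varepsilon_\fp$ (cf.\ \cite[\S4.3]{BGS}). Since each
$\varepsilon_\sigma$ is non-negative by itself, the inequality also holds with
these components included.
\end{remarks}

\subsection{Preliminaries and notation}

We put $X=Y\#Z$, $D=\deg Y\deg Z$ and $c=a+b-n$. We fix a Chow form $\Phi$ of
$X$, whose norms are taken with respect to $\oE\oplus\oE$. Given a basis $e$ of
$V$, define
\begin{equation}\label{eq:eps}
\varepsilon_v=\log\|\Phi\|_v-\log\|\Psi_e\|_v-D\log|e_1\wedge\dots\wedge e_n|_v .
\end{equation}
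By (C1), this does not depend on $e$, and it can be computed in any basis
defined over the completion at $v$ (over $\CC$, if $v$ is an embedding).

In \S\S3.2 and 3.3 we work at a fixed embedding $\sigma$. We identify
$E\otimes_\sigma\CC$ with $\CC^n$ by an orthonormal basis $e$, and denote it
again by $V$. Thus $\varepsilon_\sigma=\log\|\Phi\|-\log\|\Psi_e\|$. For $0\le t<1$,
let $H_t$ be the metric on $V\oplus V$ with quadratic form
\begin{equation}\label{eq:path}
|y|^2+|z|^2-2t\operatorname{Re}\langle y,z\rangle=|y-tz|^2+(1-t^2)|z|^2 .
\end{equation}
The metric $H_0$ is the orthogonal sum.

\subsection{The modified lagrangian}

We first consider a single module $A\hookrightarrow V\hookleftarrow B$, with
$\dim A=a$ and $\dim B=b$. Let $\pi_A,\pi_B$ be the orthogonal projections. Let
$1\ge\lambda_1\ge\lambda_2\ge\dots\ge0$ be the singular values of
$\pi_B|_A:A\to B$, which are the cosines of the principal angles between $A$
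and $B$.

\begin{lemma}\label{lem:angles}
We have $\sum_{j>c}\lambda_j^2=\tr\bigl((1-\pi_A)(1-\pi_B)\bigr)$, and
\[
\frac{d}{dt}\Bigl(\log\vol_{H_t}(A\oplus B)-\frac c2\log(1-t^2)\Bigr)
=-\sum_{j>c}\frac{t\lambda_j^2}{1-t^2\lambda_j^2}.
\]
\end{lemma}

\begin{proof}
Since $\dim(A\cap B)\ge c$, we have $\lambda_1=\dots=\lambda_c=1$. The trace
equals $n-a-b+\sum_j\lambda_j^2$, which gives the first formula. In orthonormal
bases of $A$ and $B$, the Gram matrix of $H_t$ on $A\oplus B$ is
\[
\begin{pmatrix}1&-tS\\-tS^*&1\end{pmatrix},
\]
where $S$ has singular values $\lambda_j$. Its determinant is
$\prod_j(1-t^2\lambda_j^2)=(1-t^2)^c\prod_{j>c}(1-t^2\lambda_j^2)$. This gives
the second formula.
\end{proof}

\begin{definition}
The \emph{modified lagrangian} of $Y$ and $Z$ is
\[
M(t)=\log\|\Phi\|_{H_t}-\frac{cD}2\log(1-t^2),\qquad 0\le t<1 .
\]
\end{definition}

The second term plays the part of the parameter term in the lagrangian of
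\cite[\S3.3]{AG}. Outside a set of measure zero, a point of $X$ is of the form
$[y:z]$ with $[y]$ and $[z]$ smooth points of $Y$ and $Z$. Let $\lambda_j(y,z)$
be the cosines of the principal angles between $T_y$ and $T_z$.

\begin{lemma}\label{lem:derivative}
The function $M$ is non-increasing, with
\[
M'(t)=-\int_X\sum_{j>c}\frac{t\lambda_j(y,z)^2}{1-t^2\lambda_j(y,z)^2}\;
\omega_{H_t}^{a+b-1}.
\]
\end{lemma}

\begin{proof}
The tangent space to $\widehat Y\times\widehat Z$ at $(y,z)$ is $T_y\oplus T_z$,
and the measure $\omega_{H_t}^{a+b-1}$ on $X$ is positive, of total mass $D$.
Apply Proposition \ref{prop:moment} to $X$, and Lemma \ref{lem:angles} to
$A=T_y$ and $B=T_z$.
\end{proof}

\subsection{The limit of the lagrangian is the norm of the intersection}

\begin{proposition}\label{prop:limit}
$\displaystyle\lim_{t\to1}M(t)=\log\|\Psi_e\|$.
\end{proposition}

\begin{proof}
Put $\rho=(1-t^2)^{1/2}$ and $g_t(y,z)=(y-tz,\rho z)$. By \eqref{eq:path}, $g_t$
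is an isometry from $H_t$ to $H_0$. Hence, if $w:V\oplus V\to\CC^{n+c}$ is
$H_0$-Gaussian, then $w\circ g_t$ is $H_t$-Gaussian. It follows that
\begin{equation}\label{eq:MP}
M(t)=\EE\log|P_t(w)|-Dm_{n+c},\qquad P_t(w)=\rho^{-cD}\Phi(w\circ g_t).
\end{equation}

Write $w(y,z)=Fy+Gz$, where $F$ and $G$ are $(n+c)\times n$ matrices. Suppose
that $F$ is injective. Then
\[
F=U\begin{pmatrix}R\\0\end{pmatrix},\qquad G=U\begin{pmatrix}G_1\\G_2\end{pmatrix},
\]
where $U$ is unitary and $R\in GL_n(\CC)$, both chosen measurably in terms of
$F$, and $G_2$ has $c$ rows. The map $U^{-1}w\circ g_t$ has the two blocks
$R(y-tz)+\rho G_1z$ and $\rho G_2z$. By (C1),
\[
P_t(w)=(\det U\det R)^D\;\Phi\bigl(y-tz+\rho R^{-1}G_1z,\ G_2z\bigr).
\]
As $t\to1$, this tends to
\[
P_1(w)=(\det U\det R)^D\,\Psi_e(G_2),
\]
which is not identically zero, by Lemma \ref{lem:diagonal}. The $P_t$ are
homogeneous polynomials of a fixed degree, and they converge pointwise on
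a non-empty open set. So their coefficients converge, and $P_1$ is a
polynomial.

The function $P\mapsto\EE\log|P|$ is continuous on non-zero homogeneous
polynomials of a given degree. Indeed, up to an additive constant it is
the mean of $\log|P|$ over the unit ball, and $P\mapsto\log|P|$ is continuous
with values in $L^1_{\rm loc}$. Thus $\EE\log|P_t|\to\EE\log|P_1|$.

Conditionally on $F$, the matrix $G_2$ is Gaussian. Therefore
\[
\EE\log|P_1|=D\,\EE\log|\det R|+\log\|\Psi_e\|+Dm_c .
\]
Finally, complete $F$ to a square Gaussian matrix by adding $c$ independent
columns. Multiplication by $U^{-1}$ makes it block triangular, with diagonal
blocks $R$ and a Gaussian $c\times c$ matrix. Hence
$m_{n+c}=\EE\log|\det R|+m_c$. Substituting in \eqref{eq:MP} completes the proof.
\end{proof}

\subsection{The local inequalities imply the theorem}

\begin{proof}[Proof of Theorem \ref{thm:bezout}]
At an embedding $\sigma$, Proposition \ref{prop:limit} gives
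$\varepsilon_\sigma=M(0)-\lim_{t\to1}M(t)$. By Lemma \ref{lem:derivative},
\begin{equation}\label{eq:defect}
\varepsilon_\sigma=\int_0^1\!\!\int_X\sum_{j>c}
\frac{t\lambda_j(y,z)^2}{1-t^2\lambda_j(y,z)^2}\;\omega_{H_t}^{a+b-1}\,dt\ \ge\ 0 .
\end{equation}
The integrand is continuous where $[y]$ and $[z]$ are smooth points, and the
measures have full support. So $\varepsilon_\sigma=0$ if and only if
$\sum_{j>c}\lambda_j(y,z)^2$ vanishes at all such points. By Lemma
\ref{lem:angles}, this means that $T_y^\perp$ is always orthogonal to $T_z^\perp$.

At a prime $\fp$, take for $e$ a basis of $E_\fp$. Then \eqref{eq:Psi} obtains
$\Psi_e$ from $\Phi$ by a substitution with integer coefficients. Hence
$\|\Psi_e\|_\fp\le\|\Phi\|_\fp$, that is, $\varepsilon_\fp\ge0$.

Now take for $e$ a basis of $V$ over $K$, and add \eqref{eq:eps} over all
places. By Lemma \ref{lem:diagonal},
\[
\frac1{[K:\QQ]}\sum_v\varepsilon_v=h(X)-h(Y\cdot Z)+D\,\adeg\oE .
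\]
The theorem follows from \eqref{eq:join}.
\end{proof}

\section{Heights of semistable cycles}\label{sec:zhang}

Let $Y$ be a semistable cycle of rank $a$ on $\PP(V)$. Its GIT height
\cite[\S4]{Z2} can be written as
\[
\widehat h(Y)=\inf\Bigl(\frac{h_F(Y)}{a\deg Y}+\mu(\oE)\Bigr),
\]
where $\oE$ runs over the hermitian vector bundles, over finite extensions
$K'$ of $K$, with generic fibre $V\otimes K'$. (The sign of $\mu(\oE)$ reflects
our convention that $\PP(V)$ parametrises lines.) Define
\[
\kappa_j=\frac1{2j}\log\frac{j^j}{j!}
=\frac1{2j}\sum_{i=1}^{j-1}i\log\Bigl(1+\frac1i\Bigr).
\]
The terms of the last sum increase to $1$. Hence $\kappa_1=0$,
$\kappa_2=\frac14\log2$, and $\kappa_j$ increases to $\frac12$.

\begin{theorem}\label{thm:zhang}
Let $\oE$ be a hermitian vector bundle and $Y$ a semistable cycle of rank $a$
on $\PP(V)$. Then
\[
\frac{h_F(Y)}{\deg Y}+a\,\mu(\oE)\ \ge\ \kappa_1+\dots+\kappa_a .
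\]
In particular $\widehat h(Y)\ge0$, and $\widehat h(Y)\ge\frac18\log2$ if $Y$ has
positive dimension.
\end{theorem}

We do not claim that the constant is optimal for $a\ge2$. The cycle
$Y=\PP(V)$ shows that it cannot exceed $s_a$, and we do not know whether the
inequality holds with $s_a$.

The proof first treats bundles with $\mu_{\max}\le0$, for which no hypothesis
on the cycle is needed. It then passes to the graded object of the
Harder--Narasimhan filtration. Reductions of this type go back to Ramanan
and Ramanathan \cite{RR}, and are used in the arithmetic setting in \cite{BC}.

We need Zhang's theorem on successive minima \cite[Theorem 5.2]{Z1}. Let $W$
be a geometrically irreducible subvariety of $\PP(V)$ of rank $a$. For
$1\le j\le a$, let $\zeta_j(W)$ be the infimum of the numbers $t$ such that the
Zariski closure of $\{x\in W(\overline K):h(x)\le t\}$ has dimension at least
$j-1$. The theorem states that
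\begin{equation}\label{eq:minima}
h_F(W)/\deg W\ \ge\ \zeta_1(W)+\dots+\zeta_a(W).
\end{equation}

\begin{proposition}\label{prop:nef}
If $\mu_{\max}(\oE)\le0$, then every cycle $W$ of rank $a$ on $\PP(V)$ satisfies
$h_F(W)\ge(\kappa_1+\dots+\kappa_a)\deg W$.
\end{proposition}

\begin{proof}
Extending $K$ and using additivity, we may assume that $W$ is a geometrically
irreducible variety. By \eqref{eq:minima}, it is enough to prove
$\zeta_j(W)\ge\kappa_j$. The height of a point is minus the degree of the
corresponding line, so it is non-negative. This settles $j=1$.

Let $j\ge2$ and $t>\zeta_j(W)$. There is an irreducible variety $S$ over
$\overline K$, of dimension at least $j-1$, in which the points of height at
most $t$ are dense. Let $\PP(F)$ be its linear span, and put $k=\dim F\ge j$.
The variety $S$ is not covered by finitely many proper linear subspaces of
$\PP(F)$. So for every $N\ge k$ we can choose points $[x_1],\dots,[x_N]$ of $S$,
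of height at most $t$, such that any $k$ of the $x_i$ form a basis of $F$.
Enlarge $K$ so that they are rational. For each subset $I\subset\{1,\dots,N\}$
with $k$ elements,
\[
\sum_{i\in I}h([x_i])+\adeg\overline F=\frac{-1}{2[K:\QQ]}\sum_v\log\Delta_v(I),
\qquad
\Delta_v(I)=\frac{|\bigwedge_{i\in I}x_i|_v^2}{\prod_{i\in I}|x_i|_v^2}\le1 .
\]
The left hand side is at most $kt$, since $\adeg\overline F\le0$.

At an embedding $\sigma$, let $\pi_i$ be the orthogonal projection of
$F\otimes_\sigma\CC$ onto $\CC x_i$. The Cauchy--Binet formula and the
arithmetic--geometric mean inequality give
\[
\sum_I\Delta_\sigma(I)=\det(\pi_1+\dots+\pi_N)\le(N/k)^k .
\]
Discard the finite places, average over $I$, and use the concavity of the
logarithm. We obtain
\[
kt\ \ge\ \frac12\log\Bigl(\binom Nk\Bigl(\frac kN\Bigr)^k\Bigr).
\]
Letting $N\to\infty$ gives $t\ge\kappa_k\ge\kappa_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:zhang}]
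Let $\overline Q_1,\dots,\overline Q_r$ be the successive quotients of the
Harder--Narasimhan filtration of $\oE$, with slopes $\mu_1>\dots>\mu_r$. Let
$\gr\oE$ be their orthogonal sum, with generic fibre $\gr V=\bigoplus_iV_i$.
Write $p\cdot\mu=\sum_ip_i\mu_i$. Choose integers $\nu_1>\dots>\nu_r$ such that,
on the finite set of multi-indices $p$ with $\sum_ip_i=a\deg Y$, the function
$p\mapsto p\cdot\nu$ is injective, and $p\cdot\mu<p'\cdot\mu$ implies
$p\cdot\nu<p'\cdot\nu$. A positive multiple of a general rational vector near
$(\mu_i)$ has these properties.

A splitting of the filtration identifies $V$ with $\gr V$, and decomposes a
Chow form of $Y$ as $\Phi=\sum_p\Phi_p$. Let $q$ minimise $p\cdot\nu$ among the
indices with $\Phi_p\ne0$. Another splitting, over any extension field,
changes the elements of $V_i$ by elements of the $V_j$ with $j<i$. This only
adds terms of strictly larger $\nu$-weight. So $q$ and $\Phi_q$ do not depend
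on the splitting. The index $q$ also minimises $p\cdot\mu$, and \eqref{eq:HM}
gives
\begin{equation}\label{eq:weight}
q\cdot\mu\le a\deg Y\;\mu(\oE).
\end{equation}

Let $\gamma(\tau)$ act on $V_i$ as $\tau^{\nu_i}$. Then
\begin{equation}\label{eq:degeneration}
\tau^{-q\cdot\nu}\,\Phi(u\circ\gamma(\tau))
\end{equation}
is a polynomial in $\tau$ with constant term $\Phi_q(u)$. By (C3), $\Phi_q$ is
a Chow form of a cycle $Y_0$ on $\PP(\gr V)$, with the same rank and degree as
$Y$.

We claim that $\|\Phi\|_v\ge\|\Phi_q\|_v$ at every place, the norms being those
of $\oE$ and $\gr\oE$. At a prime $\fp$, use a splitting of the filtration of
$E_\fp$. The coefficients of $\Phi_q$ are then some of those of $\Phi$. At an
embedding, use the orthogonal splitting. For $|\tau|=1$, the map $\gamma(\tau)$
is unitary, so it preserves the law of a Gaussian $u$. Jensen's inequality
for \eqref{eq:degeneration} on the unit circle now gives
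$\EE\log|\Phi(u)|\ge\EE\log|\Phi_q(u)|$. This proves the claim, and hence
$h_F(Y)\ge h_F(Y_0)$.

Finally, multiply the archimedean norms of $\overline Q_i$ by $e^{\mu_i}$. Each
summand becomes semistable of slope zero, so Proposition \ref{prop:nef}
applies to the new orthogonal sum. Since $\Phi_q$ is multihomogeneous, the
height of $Y_0$ changes by exactly $q\cdot\mu$. Therefore
\[
h_F(Y)+q\cdot\mu\ \ge\ h_F(Y_0)+q\cdot\mu\ \ge\ (\kappa_1+\dots+\kappa_a)\deg Y .
\]
Together with \eqref{eq:weight}, this proves the theorem.
\end{proof}

\section{Examples}

\subsection{Linear subspaces}

If $Y=\PP(A)$ and $Z=\PP(B)$ with $A+B=V$, the numbers $\lambda_j=\cos\theta_j$ are
constant on $X$, and \eqref{eq:defect} becomes
\[
\varepsilon_\sigma=-\sum_{j>c}\log\sin\theta_j .
\]
Theorem \ref{thm:bezout} then reads $\adeg\overline A+\adeg\overline B\le
\adeg\overline{A\cap B}+\adeg\oE$. Equality holds for coordinate subspaces of the
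trivial bundle. Thus $C$ in \eqref{eq:intro} cannot be negative, for any values
of $n$, $a$ and $b$.

\subsection{Cycles in separate variables}

Equality also occurs for non-linear cycles. Let $\oE=\oE_1\oplus\oE_2$ be an
orthogonal sum, and let $Y_1$ and $Z_2$ be arbitrary cycles on $\PP(V_1)$ and
$\PP(V_2)$. Put $Y=Y_1\#\PP(V_2)$ and $Z=\PP(V_1)\#Z_2$. Then $Y\cdot Z=Y_1\#Z_2$,
and \eqref{eq:join} shows that the two sides of Theorem \ref{thm:bezout} are
equal. In agreement with the last assertion of the theorem, the normal
spaces of $Y$ lie in $V_1$ and those of $Z$ lie in $V_2$.

\subsection{Complete intersections}

Let $\oE=\ZZ^n$ with the standard metric. For a form $f\in\ZZ[x_1,\dots,x_n]$ of
degree $d$ with coprime coefficients, put
\[
m(f)=\EE\log|f(x)|-d\,\EE\log|x_1|,
\]
where $x$ is a Gaussian vector in $\CC^n$. A primitive Chow form of the
hypersurface $f=0$ is $f(u_1\wedge\dots\wedge u_{n-1})$, so the height of this
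hypersurface is $m(f)$. Suppose that $f_1,\dots,f_r$ are such forms, of degrees
$d_1,\dots,d_r$ with $r<n$, and that they define a cycle $W$ of codimension $r$.
Repeated use of Theorem \ref{thm:bezout} gives
\[
h(W)\le d_1\cdots d_r\sum_{i=1}^r\frac{m(f_i)}{d_i}.
\]
There is no additional term depending on $n$ or $r$. By \S5.2, equality holds
when the $f_i$ involve disjoint sets of variables.

\begin{thebibliography}{BGS}

\bibitem[AG]{AG} L. \'Alvarez-C\'onsul and O. Garc\'{\i}a-Prada,
Hitchin--Kobayashi correspondence, quivers, and vortices, \emph{Comm. Math.
Phys.} \textbf{238} (2003), 1--33.

\bibitem[BaC]{BaC} F. Barthe and D. Cordero-Erausquin, A Gaussian correlation
inequality for plurisubharmonic functions, preprint (2022).

\bibitem[Bo]{Bo} J.-B. Bost, Semi-stability and heights of cycles,
\emph{Invent. Math.} \textbf{118} (1994), 223--253.

\bibitem[BC]{BC} J.-B. Bost and H. Chen, Concerning the semistability of tensor
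products in Arakelov geometry, \emph{J. Math. Pures Appl.} \textbf{99} (2013),
436--488.

\bibitem[BGS]{BGS} J.-B. Bost, H. Gillet and C. Soul\'e, Heights of projective
varieties and positive Green forms, \emph{J. Amer. Math. Soc.} \textbf{7} (1994),
903--1027.

\bibitem[CY]{CY} H. Chen and Y. Yuan, On the tensor product of semistable
Hermitian adelic vector bundles over an adelic curve, arXiv:2611.28474.

\bibitem[CH]{CH} M. Cornalba and J. Harris, Divisor classes associated to
families of stable varieties, with applications to the moduli space of curves,
\emph{Ann. Sci. \'Ecole Norm. Sup.} \textbf{21} (1988), 455--475.

\bibitem[Fu]{Fu} W. Fulton, \emph{Intersection Theory}, 2nd ed., Springer, 1998.

\bibitem[GKZ]{GKZ} I. M. Gelfand, M. M. Kapranov and A. V. Zelevinsky,
\emph{Discriminants, Resultants, and Multidimensional Determinants},
Birkh\"auser, 1994.

\bibitem[Gr]{Gr} D. Grayson, Reduction theory using semistability,
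\emph{Comment. Math. Helv.} \textbf{59} (1984), 600--634.

\bibitem[KN]{KN} G. Kempf and L. Ness, The length of vectors in representation
spaces, Lecture Notes in Math. \textbf{732}, Springer, 1979, 233--243.

\bibitem[K]{K} A. D. King, Moduli of representations of finite dimensional
algebras, \emph{Quart. J. Math. Oxford} \textbf{45} (1994), 515--530.

\bibitem[P]{P} P. Philippon, Sur des hauteurs alternatives III, \emph{J. Math.
Pures Appl.} \textbf{74} (1995), 345--365.

\bibitem[PS]{PS} D. H. Phong and J. Sturm, Stability, energy functionals, and
K\"ahler--Einstein metrics, \emph{Comm. Anal. Geom.} \textbf{11} (2003), 565--597.

\bibitem[RS]{RS} A. Rabindranath and W. Sawin, Positivity of GIT heights of
zero-cycles and hyperplane arrangements, preprint (2015).

\bibitem[RR]{RR} S. Ramanan and A. Ramanathan, Some remarks on the instability
flag, \emph{T\^ohoku Math. J.} \textbf{36} (1984), 269--291.

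\bibitem[Sc]{Sc} W. M. Schmidt, \emph{Diophantine Approximations and Diophantine
Equations}, Lecture Notes in Math. \textbf{1467}, Springer, 1991.

\bibitem[SV]{SV} T. Struppeck and J. D. Vaaler, Inequalities for heights of
algebraic subspaces and the Thue--Siegel principle, in \emph{Analytic Number
Theory}, Birkh\"auser, 1990, 493--528.

\bibitem[St]{St} U. Stuhler, Eine Bemerkung zur Reduktionstheorie quadratischer
Formen, \emph{Arch. Math.} \textbf{27} (1976), 604--610.

\bibitem[Z1]{Z1} S. Zhang, Positive line bundles on arithmetic varieties,
\emph{J. Amer. Math. Soc.} \textbf{8} (1995), 187--221.

\bibitem[Z2]{Z2} S. Zhang, Heights and reductions of semi-stable varieties,
\emph{Compositio Math.} \textbf{104} (1996), 77--105.

\end{thebibliography}

\end{document}
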